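\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\hh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\sgn}{sgn}

\title{The limit shape and arctic curve of the Gamma-disordered Aztec diamond}
\author{Claude}
\date{Autonomous unpublished manuscript}

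\begin{document}

\begin{abstract}
We determine the limit shape of the Aztec diamond with independent Gamma edge weights, introduced by Duits and Van Peski, for all values of its two parameters. The limiting height is the saddle value of an explicit solution of the equation $\partial_\rho^2\Phi+(\pi^2+1/\rho)\partial_v^2\Phi=0$.

The arctic curve is the envelope of a family of lines with trigamma coefficients. It passes through the four turning points, which were its only known points. Outside it the matching is exactly frozen, beyond a layer of width at most $n^{2/3}$ up to logarithms.

Disorder changes the geometry in two ways. The height leaves the frozen regions with exponent $2$ rather than $3/2$, and the curve has contact of order three with three sides of the diamond. The main input is an exact formula for the free energy of any number of paths on a cylinder.
\end{abstract}

\maketitle
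\tableofcontents

\section{Introduction}

Duits and Van Peski \cite{DVP} found an exactly solvable dimer model with independent random edge weights, and located the four boundary points at which its frozen regions meet. This paper determines the rest of the macroscopic picture: the limit shape and the entire arctic curve.

\begin{defi}\label{def:model}
The Aztec diamond of size $n$ has white vertices $(i-\frac12,j)$ for $1\le i\le n$, $0\le j\le n$, and black vertices $(i,j-\frac12)$ for $0\le i\le n$, $1\le j\le n$. The second coordinate increases downward, and edges join nearest neighbors. Each edge lies on one of the faces centered at $(i-\frac12,j-\frac12)$, $1\le i,j\le n$, and is called NW, NE, SW or SE according to its position there.

Fix $\alpha,\beta>0$. The NW and SW edges of this face have weights $a_{i,j}\sim\Gamma(\alpha)$ and $b_{i,j}\sim\Gamma(\beta)$, all independent and of unit scale. The other edges have weight $1$. Given the weights, a perfect matching is sampled with probability proportional to its weight. The symbol $\P$ refers to both sources of randomness.
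\end{defi}

For $0\le i,j\le n$, the \emph{height} $H_n(i,j)$ is the number of white vertices in row $j$, to the right of $(i,j)$, which are matched downward. In the coordinates $(X,Y)=(i/n,j/n)$ it satisfies $\max(P_0,P_2)\le H_n/n\le\min(P_1,P_3)$, where
\[
P_0=0,\qquad P_1=1-Y,\qquad P_2=1-X-Y,\qquad P_3=1-X .
\]
For $m=0,1,2,3$, the equality $H_n(i,j)=nP_m$ forces the matching to be frozen in the rectangle between $(i,j)$ and the SE, SW, NW or NE corner respectively. We write $\Psi_k=(\log\Gamma)^{(k+1)}$.

\subsection{History and motivation}
For constant weights the arctic curve was found by Jockusch, Propp and Shor \cite{JPS}, and the limit shape by Cohn, Elkies and Propp \cite{CEP}. General domains are governed by the variational principle of Cohn, Kenyon and Propp \cite{CKP}. That theory is explicit because the surface tension can be computed by Fourier analysis, which is unavailable for independent random weights.

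In physics, such weights model a lattice of lines in a random medium \cite{ZLH}. Its free energy was predicted with replica methods by Kardar and Nelson \cite{KN}, Kardar \cite{Kar}, and Emig and Kardar \cite{EK}. Johnston and O'Connell \cite{JO} gave a formal variational description for many non-intersecting log-Gamma polymers. Rigorous results exist for disorder that is constant along rows or columns \cite{BPZ,MT}.

For the model of Definition \ref{def:model}, Duits and Van Peski computed the free energy and matched each slice with a polymer model. From the four extreme slices they showed that the West, North, South and East turning points concentrate at
\begin{equation}\label{eq:turning}
\Big(0,\frac{\Psi_1(\beta)}{\Psi_1(\alpha)+\Psi_1(\beta)}\Big),\quad
\Big(\frac{\Psi_1(\alpha+\beta)}{\Psi_1(\alpha)},0\Big),\quad
\Big(\frac{\Psi_1(\alpha+\beta)}{\Psi_1(\beta)},1\Big),\quad
\Big(1,\frac{\beta}{\alpha+\beta}\Big).
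\end{equation}
The fluctuations have order $n^{2/3}$ at the first three points and $n^{1/2}$ at the last. As far as we know, no asymptotics were available for the interior slices, and no explicit limit shape was known for a dimer model with i.i.d.\ edge weights.

\subsection{The limit shape}
The answer is built from one special function.

\begin{defi}
For $\rho>0$ and $\xi\in\R$, let $\Theta(\rho,\xi)\in(-\frac12,\frac12)$ be the solution of $\xi=\Theta+\pi\rho\tan(\pi\Theta)$. Put
\[
\omega(\rho,a)=\sum_{l\ge0}\partial_\xi\Theta\big(\rho,a+l+\tfrac12\big),\qquad a\in\R .
\]
On the half-plane $\HH=\{(\rho,v):\rho>0\}$, define
\[
\Phi_{X,Y}(\rho,v)=Y\,\omega(\rho,v+\alpha)-X\,\omega(\rho,v)+(1-Y)\,\omega(\rho,v-\beta).
\]
\end{defi}

We will see that $\omega$ is the harmonic measure of the negative half-line for the operator
\[
\mathcal L=\partial_\rho^2+(\pi^2+1/\rho)\,\partial_v^2 .
\]
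Thus $\mathcal L\Phi_{X,Y}=0$, and $\Phi_{X,Y}$ has boundary value $P_m(X,Y)$ on the interval $I_m$, where
\[
I_0=(\beta,\infty),\qquad I_1=(0,\beta),\qquad I_2=(-\alpha,0),\qquad I_3=(-\infty,-\alpha).
\]

\begin{thm}\label{thm:shape}
For all $\alpha,\beta>0$, as $n\to\infty$,
\[
\max_{0\le i,j\le n}\Big|\frac{H_n(i,j)}{n}-\hh\Big(\frac in,\frac jn\Big)\Big|\longrightarrow0\quad\text{in probability}.
\]
Here $\hh$ is the continuous function given on $(0,1)^2$ by
\begin{equation}\label{eq:minimax}
\hh(X,Y)=\inf_{\mathsf c}\ \sup_{u\in\mathsf c}\ \Phi_{X,Y}(u),
\end{equation}
where $\mathsf c$ ranges over the curves in $\HH$ joining $I_0$ to $I_2$.
\end{thm}

\subsection{The arctic curve}
Let $\psi(a)=\sgn(a)\Psi_1(|a|)$ and
\[
\cN_{X,Y}(v)=Y\psi(v+\alpha)-X\psi(v)+(1-Y)\psi(v-\beta).
\]
Let $\cF_m$ be the set of $(X,Y)\in(0,1)^2$ such that $(-1)^m\cN_{X,Y}(v)\le0$ for some $v\in I_m$. Let $\cD$ be the rest of the open square.

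\begin{thm}\label{thm:arctic}
For all $\alpha,\beta>0$ the following hold.
\begin{enumerate}
\item The set $\cD$ is open and convex. For $(X,Y)\in\cD$, the function $\Phi_{X,Y}$ has exactly one critical point, and $\hh(X,Y)$ is its critical value. On $\cD$ the function $\hh$ is real-analytic and $\max(P_0,P_2)<\hh<\min(P_1,P_3)$.
\item The sets $\cF_m$ are pairwise disjoint, and $\hh=P_m$ on $\cF_m$.
\item For each compact $\mathcal K\subset(0,1)^2$ there are $c,C>0$ with the following property. If $(i/n,j/n)\in\mathcal K\cap\cF_m$ lies at distance $bn^{-1/3}$ from $\cD$, then
\[
\P\big(H_n(i,j)\ne nP_m(i/n,j/n)\big)\le Cn\,e^{-cb^3}.
\]
\end{enumerate}
\end{thm}

By Theorem \ref{thm:shape} and part (1), the frozen corners do not penetrate macroscopically into $\cD$. By part (3), they fill the outside of $\cD$. So $\partial\cD$ is the limit of the actual frozen boundary, and the law of large numbers \eqref{eq:turning} extends to every slice. There is a single liquid region, with no interior facet, at every temperature.

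\begin{thm}\label{thm:geometry}
The curve $\partial\cD$ has the following properties.
\begin{enumerate}
\item For each $v\notin\{-\alpha,0,\beta\}$, the linear system $\cN_{X,Y}(v)=\cN'_{X,Y}(v)=0$ has a unique solution $(X,Y)$. The curve consists of these points and their limits as $v\to0,-\alpha,\beta,\infty$. The limits are the four points \eqref{eq:turning}.
\item At tangential displacement $s$ from a turning point, the distance from the curve to the side of the square is of order $|s|^3$ at the West, North and South points. It is of order $s^2$ at the East point.
\item At every other point of the curve, $|\hh-P_m|\sim c\,\delta^2$ at distance $\delta$ along the inward normal, for some $c>0$ depending on the point.
\end{enumerate}
\end{thm}

Part (2) matches the exponents of \cite{DVP}. The curve is one lattice step away from the side when $ns$ has order $n^{2/3}$ in the cubic case, and order $n^{1/2}$ in the quadratic case. Part (3) says that the density of paths vanishes linearly at the edge, as predicted in \cite{KN}. For constant weights it vanishes like a square root. Replacing $\psi(a)$ by its large-$a$ approximation $1/a$ recovers the ellipse of \cite{JPS}.

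\begin{rmk}
We do not prove the predicted $(\log n)^2$ variance of the height, nor limit laws for the turning points. The bound in Theorem \ref{thm:arctic}(3) is one-sided and probably not sharp: a linearly vanishing density suggests that the frozen boundary fluctuates on the scale $n^{1/2}$ away from the turning points.
\end{rmk}

\subsection{Outline of proofs and rest of the paper}
Section \ref{sec:prelim} realizes all the Aztec diamonds as slices of one monotone growth process on $\Z^3$. Section \ref{sec:formula} analyzes formula \eqref{eq:minimax} and proves the deterministic statements. It exhibits $\hh$ as an envelope of harmonically moving planes, in the sense of Kenyon and Prause \cite{KP}.

The main task is to identify the planes which the growth process preserves. We add a fourth lattice direction, along which the weights become Brownian in a limit. Section \ref{sec:concave} gives variational estimates that are uniform in this limit. Section \ref{sec:cylinder} solves the model on a cylinder and computes the limiting surface tension. Section \ref{sec:planes} transfers the result back to $\Z^3$ and proves Theorem \ref{thm:shape}. The use of commuting transfer matrices there is in the spirit of \cite{RS}, and the final comparison is the viscosity method of \cite{Rez,Zha}. Section \ref{sec:frozen} proves exact freezing by comparison with a single polymer path.

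\section{Preliminaries on height functions, flips and shuffling}\label{sec:prelim}

Let $e_0,\dots,e_3$ be the standard basis of $\Z^4$, and attach to these directions the parameters
\[
\lambda_0<\lambda_1=-\alpha<\lambda_2=0<\lambda_3=\beta .
\]
The direction $e_0$ is auxiliary. We identify a vector $p$ with the linear function $x\mapsto p\cdot x$.

\begin{defi}
For $i<j$, the \emph{tile} $(x;i,j)$ is the square with vertices $x,x+e_i,x+e_j,x+e_i+e_j$. A \emph{tiling} is the set of tiles swept out by a monotone lattice path when one repeatedly replaces consecutive steps $e_i,e_j$ with $i<j$ by $e_j,e_i$. Its boundary is the union of the first and last paths.

A \emph{height function} is an integer function on the vertices which, in each tile, increases by $0$ or $1$ along each edge and from $x+e_i$ to $x+e_j$. Given a weight $\gamma>0$ for each tile, the weight of $h$ is
\[
\prod_{(x;i,j)}\gamma^{\,h(x+e_j)-h(x+e_i)} .
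\]
Fixing the boundary values $g$ gives a partition function $Z(g)$ and a \emph{Gibbs measure}. By \emph{Gamma weights} we mean independent weights, with law $\Gamma(\lambda_j-\lambda_i)$ on the tile $(x;i,j)$.
\end{defi}

Height functions are closed under $\vee$ and $\wedge$, and the logarithm of the weight is linear in $h$. So the four functions theorem \cite{AD} shows that the Gibbs measure is stochastically increasing in $g$, and that
\begin{equation}\label{eq:super}
Z(g)Z(g')\le Z(g\vee g')Z(g\wedge g'),\qquad Z(g+1)=Z(g).
\end{equation}

\subsection{Flips}
Consider a unit cube with base $x$ and directions $i<j<k$. A \emph{flip} replaces its three tiles around $x+e_j$ by its three tiles around $x+e_i+e_k$. If the old tiles of types $(i,j),(j,k),(i,k)$ have weights $a,b,c$, the new ones receive the weights
\[
a'=\frac{ac}{a+b},\qquad b'=\frac{bc}{a+b},\qquad c'=a+b .
\]
This is Lusztig's move \cite{Lus}, which plays the role of urban renewal. We abbreviate $h_i=h(x+e_i)$, $h_{ij}=h(x+e_i+e_j)$, and so on.

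\begin{lemma}\label{lem:flip}
A flip sends Gamma weights to Gamma weights. It preserves the partition function and the joint law of the heights at all other vertices. A sample of the new Gibbs measure is obtained from a sample of the old one by setting
\begin{equation}\label{eq:rule}
h_{ik}=\begin{cases}\max(h_k,\,h_{ij})&\text{with probability }a/(a+b),\\ \min(h_i+1,\,h_{jk})&\text{with probability }b/(a+b).\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
The first claim is Lukacs' property \cite{Luk}, used as in \cite{DVP}: $a+b$ is independent of $a/(a+b)$, and multiplying this Beta variable and its complement by $c$ gives independent Gamma variables.

Fix the heights at the six outer vertices, and put $\delta=h_k-h_i$ and $\delta'=h_{jk}-h_{ij}$. Sum over the central height and divide by $c^{\delta'}$. Both before and after the flip, the result is $1$, $a+b$, $1$ for $(\delta,\delta')=(0,0),(1,0),(0,1)$. For $(1,1)$ it is $b$ or $a$, according as $h_{ij}-h_i$ is $0$ or $1$. In all other cases it is $0$.

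Finally, the allowed values of $h_{ik}$ are the two values in \eqref{eq:rule}. When they differ, their weights are in the ratio $a':b'=a:b$.
\end{proof}

\subsection{The growth process}
Let $\mathbb O=\{x\in\Z^3:x_1,x_3\ge0\ge x_2\}$, and extend the planes $P_m$ to $\R^3$ by
\[
P_0=0,\qquad P_1=x_3,\qquad P_2=x_2+x_3,\qquad P_3=x_1+x_2+x_3 .
\]
The point $(X,Y)$ corresponds to $x=(Y,-X,1-Y)$.

On the three faces of $\mathbb O$, place Gamma weights and set $h=\max(P_0,P_2)$. Then flip the unit cubes one at a time, starting at the origin, with an independent coin for each use of \eqref{eq:rule}. This defines $h$ on all of $\mathbb O$, and the result does not depend on the order of the flips. It is the shuffling algorithm written for heights.

A box $y+[-N_1,0]\times[0,N_2]\times[-N_3,0]$ has a \emph{top tiling}, made of its three faces through the \emph{apex} $y$. Its other three faces form the \emph{bottom tiling}. The two tilings have the same boundary, which consists of six edges of the box.

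Take a cubical box whose bottom tiling lies on the faces of $\mathbb O$. There $\max(P_0,P_2)$ is the only height function with its boundary values. Indeed, a height function is nondecreasing along $e_1,e_2,e_3$ and $e_3-e_2$, and it increases by at most $1$ along $e_3$. By Lemma \ref{lem:flip}, every intermediate tiling therefore carries Gamma weights, and $h$ is Gibbs on it. In particular this holds for the top tiling of any box in $\mathbb O$. Monotonicity along $e_1$, $e_2$ and $e_2-e_1$ gives
\begin{equation}\label{eq:bounds}
\max(P_0,P_2)\le h\le\min\big(P_1,\max(P_3,0)\big).
\end{equation}

\begin{lemma}\label{lem:aztec}
The array $(h(j,-i,n-j))_{0\le i,j\le n}$ has the law of $H_n$.
\end{lemma}

\begin{proof}
In a large box, flip the cubes whose base satisfies $x_1+x_3\le n-1$. Put $h_j(i)=h(j,-i,n-j)$ and $h'_j(i)=h(j,-i,n-j+1)$. By \eqref{eq:bounds}, the only random heights on the resulting tiling are $h_j(i)$ for $1\le i,j\le n-1$ and $h'_j(i)$ for $1\le i,j\le n$. Define edge indicators on the face $(i-\frac12,j-\frac12)$ by
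\begin{align*}
\mathrm{NW}&=h_{j-1}(i-1)-h'_j(i),&\mathrm{NE}&=h'_j(i)-h_{j-1}(i),\\
\mathrm{SW}&=h'_j(i)-h_j(i-1),&\mathrm{SE}&=1+h_j(i)-h'_j(i).
\end{align*}
They sum to $1$ at each vertex of the Aztec diamond, and they lie in $\{0,1\}$ exactly when $h$ is a height function. This is a bijection with perfect matchings, under which $h_j(i)=H_n(i,j)$. The NW and SW indicators are the exponents of the tiles of types $(1,2)$ and $(2,3)$, whose weights have laws $\Gamma(\alpha)$ and $\Gamma(\beta)$.
\end{proof}

\section{The saddle point formula and its arctic curve}\label{sec:formula}

\subsection{The function $\omega$}

\begin{lemma}\label{lem:omega}
The function $\omega$ is real-analytic on $\HH$. With $K=-\partial_a\omega$, it has the following properties.
\begin{enumerate}
\item $\mathcal L\Theta=\mathcal L\omega=0$, $K>0$, $\omega(\rho,+\infty)=0$, and $\omega(\rho,a)+\omega(\rho,-a)=1$.
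\item It extends analytically to each point $(0,a)$ with $a\ne0$, and there $\omega=\mathbf 1_{a<0}+\rho\psi(a)+O(\rho^2)$.
\item $K/\rho\to\infty$ as $(\rho,a)\to(0,0)$, and $K\sim\rho/(a^2+\pi^2\rho^2)$ as $(\rho,a)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=\xi-\Theta=\pi\rho\tan(\pi\Theta)$, $\mathsf D=\zeta^2+\pi^2\rho^2+\rho$ and $\phi=\Theta_\xi$. Implicit differentiation gives
\[
\phi=\rho/\mathsf D,\qquad\Theta_\rho=-(\zeta/\rho)\phi,\qquad\phi_\xi=-2\rho\zeta\,\mathsf D^{-2}(1-\phi).
\]
The series defining $\omega$ converges locally uniformly, also in complex neighborhoods.

(1) Since $\zeta/\rho$ is a function of $\Theta$ alone, we have $\Theta_{\rho\rho}=(\zeta^2\rho^{-2}\phi)_\xi$. Hence $\mathcal L\Theta=(\mathsf D\rho^{-2}\phi)_\xi=(1/\rho)_\xi=0$, and so $\mathcal L\omega=0$.

Substituting $t=\tan(\pi\Theta)$ gives, for integers $l\ge0$,
\[
\int e^{2\pi\ii l\xi}\phi\,d\xi=\int\Big(\frac{1+\ii t}{1-\ii t}\Big)^le^{2\pi^2\ii l\rho t}\frac{dt}{\pi(1+t^2)}=\mathbf 1_{l=0},
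\]
by closing the contour in the upper half-plane. Thus $\sum_{l\in\Z}\phi(\rho,\xi+l)=1$. Since $\phi$ is even, this is the reflection identity. So $K$ is even, and for $a\ge0$ every term of its series is positive.

(2) For $\xi=a+l+\frac12$ with $a>0$, we have $\zeta=a+l+\frac1\pi\arctan(\pi\rho/\zeta)$. So $\zeta$ is analytic near $\rho=0$, uniformly in $l$, and $\phi=\rho(a+l)^{-2}(1+O(\rho))$. Sum over $l$, and reflect to cover $a<0$.

(3) Let $a\ge0$. Near the origin, the same equation with $l=0$ gives $\zeta\to0$ and $\zeta^2\ge\rho/2$. Hence $K\ge-\phi_\xi(\rho,a+\frac12)\ge c\rho\zeta^{-3}$.

Near infinity, $\mathsf D\sim\xi^2+\pi^2\rho^2$ and $|\phi_{\xi\xi}|\le C\rho\mathsf D^{-2}$. Comparing the series for $K$ with an integral gives
\[
|K(\rho,a)-\phi(\rho,a)|\le\int_a^\infty|\phi_{\xi\xi}|\,d\xi\le C\rho(a^2+\rho^2)^{-3/2}.\qedhere
\]
\end{proof}

\subsection{Critical points}
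For $u=(\rho,v)\in\HH$, let
\[
\mathbf p(u)=(p_1,p_2,p_3),\qquad p_i=\omega(\rho,v-\lambda_i),\qquad\Sigma=\mathbf p(\HH).
\]
The four positive functions $(\omega_0,\omega_1,\omega_2,\omega_3)=(1-p_3,\,p_3-p_2,\,p_2-p_1,\,p_1)$ have the indicators of $I_0,\dots,I_3$ as boundary values. For $x\in\R^3$, put
\[
\Phi_x=x\cdot\mathbf p=\sum_mP_m(x)\,\omega_m,\qquad\cN_x(v)=\partial_\rho\Phi_x(0,v)=\sum_ix_i\psi(v-\lambda_i).
\]
The definitions of $\hh$, $\cF_m$ and $\cD$ extend by homogeneity to the open cone
\[
\cC=\{\max(P_0,P_2)<\min(P_1,P_3)\}=\{x_1,x_3>0>x_2,\ x_1+x_2+x_3>0\}.
\]
We regard $\HH$ as a disc, and call its boundary points $\lambda_1,\lambda_2,\lambda_3,\infty$ \emph{singular}.

\begin{lemma}\label{lem:max}
Every component of $\{\Phi_x>c\}$ contains a one-sided neighborhood of some $I_m$ with $P_m(x)>c$. The same holds with the inequalities reversed.
\end{lemma}

\begin{proof}
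Otherwise $\limsup\Phi_x\le c$ at every nonsingular boundary point of the component. Let $\beta_t(\rho,v)=\omega(\rho,v-t)-\omega(\rho,v+t)$. The function
\[
1-\beta_{1/\epsilon}(\rho,v)+\sum_i\beta_\epsilon(\rho,v-\lambda_i)
\]
is nonnegative and is annihilated by $\mathcal L$. Its lower limit is at least $1$ at each singular point, and it tends to $0$ pointwise as $\epsilon\to0$. Subtract a large fixed multiple of it from $\Phi_x$, apply the maximum principle, and let $\epsilon\to0$. This gives $\Phi_x\le c$ on the component, a contradiction.
\end{proof}

\begin{prop}\label{prop:candidate}
Parts (1) and (2) of Theorem \ref{thm:arctic} hold. Moreover, $\hh$ is Lipschitz, and it is differentiable at every point of $\cC$ with $\nabla\hh\in\overline\Sigma$. On $\partial\cC$ it extends continuously by $\max(P_0,P_2)=\min(P_1,P_3)$.
\end{prop}

\begin{proof}
\emph{Bounds.} The function $\hh$ is Lipschitz because $\mathbf p$ is bounded. Clearly $\hh\ge\max(P_0,P_2)$. On curves running close to $\overline{I_1}$ the function $\omega_3$ is small, so $\hh\le P_1$. Similarly $\hh\le P_3$.

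\emph{Singular points.} Let $x$ range over a compact subset of $\cC$. Since $\partial_v\Phi_x=-\sum x_iK(\rho,v-\lambda_i)$, parts (2) and (3) of Lemma \ref{lem:omega} show that $\partial_v\Phi_x\ne0$ in fixed neighborhoods of the singular points. Also $(-1)^m\cN_x>0$ near both ends of $I_m$. So each $\cF_m$ is closed in $\cC$, and $\cD$ is open and convex.

\emph{Frozen regions.} Let $x\in\cF_0$, with $\cN_x(v)\le0$ and $v\in I_0$. We have $\partial_\rho\omega_m>0$ on $I_0$ for $m\ne0$, so necessarily $P_2(x)<P_0(x)$. The function $\Phi_x-\epsilon(1-\omega_0)$ is smaller than $P_0$ just inside the point $(0,v)$. For small $\epsilon$, Lemma \ref{lem:max} shows that this component of its sublevel set reaches $I_2$. So $\hh\le P_0+\epsilon$, and therefore $\hh(x)=P_0(x)$.

The set $\cF_2$ is treated in the same way. On $\cF_1$ we get $P_1<P_3$ and a curve from $I_1$ to $I_3$ on which $\Phi_x\ge P_1-\epsilon$. Every curve in \eqref{eq:minimax} crosses it, so $\hh=P_1$. The same applies to $\cF_3$. These values and strict inequalities show that the four sets are disjoint.

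\emph{Critical points.} Suppose that $x\ne0$ and that $\Phi_x$ has a critical point $u$ with value $c$. The leading Taylor term of $\Phi_x-c$ at $u$ is harmonic after a linear change of variables. So $u$ is surrounded by $2d\ge4$ sectors in which $\Phi_x-c$ alternates in sign. Two sectors of the same sign cannot lie in one component, since they would enclose a sector of the other sign, against the maximum principle.

By Lemma \ref{lem:max}, the sectors lead to distinct intervals $I_m$, in the same cyclic order. Hence $d=2$, the critical point is nondegenerate, and the $P_m(x)$ alternate around $c$. In particular $x$ or $-x$ lies in $\cC$.

If $x\in\cC$, we obtain curves through $u$ from $I_0$ to $I_2$ and from $I_1$ to $I_3$. Away from $u$ they satisfy $\Phi_x<c$ and $\Phi_x>c$ respectively. Thus $\hh(x)=c$, this value lies strictly between the bounds, and $x\in\cD$. A second critical point would have the same value, and its high curve could meet the low curve of $u$ only at $u$. So the critical point is unique.

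\emph{The liquid region.} The set of $x\in\cD$ for which a critical point exists is open, by nondegeneracy. It is nonempty, since for any $u$ the two linear equations $\nabla\Phi_x(u)=0$ have a solution $x\ne0$. It is also closed in $\cD$. Indeed, critical points cannot approach a singular point, and if they approach $(0,v)$ with $v\in I_m$, then the limit $x$ satisfies $\cN_x(v)=0$ and lies in $\cF_m$. So this set is all of $\cD$. By the implicit function theorem, $\hh$ is analytic there and $\nabla\hh(x)=\mathbf p(u(x))$.

Finally, let $x\in\cD$ tend to a point of $\cF_m$. The same argument shows that $u(x)$ accumulates only on $I_m$. So $\nabla\hh(x)\to\nabla P_m\in\overline\Sigma$, which gives differentiability on $\cF_m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:geometry}}
(1) The function $\Psi_1$ is strictly log-convex, so $\psi'/\psi$ is injective on $\R\setminus\{0\}$. Hence the equations $\cN_x(v)=\cN_x'(v)=0$ determine $x$ up to scale. Let $\rho\to0$ in the equations $\partial_\rho\Phi_x=\rho^{-1}\partial_v\Phi_x=0$ at $(\rho,v)$. This shows that a solution exists in $\overline\cD$, and it is not in $\cD$.

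Conversely, at a boundary point of $\cD$ lying in $\cF_m$, the function $(-1)^m\cN_x$ has minimum $0$ on $I_m$. So the point solves the system. The limits at singular $v$ are computed next. Letting $v$ approach a singular point from both sides in the inequalities defining $\cD$ shows that $\overline\cD$ meets each side only at the corresponding limit.

(2) Let $w=v-\lambda_i\to0$, and write $\cN_x(v)=x_i\psi(w)+A(x,v)$. We have $\psi(w)=\sgn(w)w^{-2}+O(1)$ and $\psi'(w)=-2|w|^{-3}+O(1)$. So the solution tends to the point with $x_i=0$ and $A(x,\lambda_i)=0$, which is the corresponding point of \eqref{eq:turning}. There $A_v\ne0$, by injectivity of $\psi'/\psi$. The two equations now give
\[
x_i\sim\tfrac12A_v|w|^3,\qquad A(x,\lambda_i)\sim-\tfrac32A_vw .
\]
Since $A(x,\lambda_i)$ is an affine coordinate along the side, the contact is cubic.

As $v\to\pm\infty$, put $\epsilon=-\psi'(v)/\psi(v)\sim1/v$. Then $\psi(v-\lambda)/\psi(v)=1+\lambda\epsilon+\lambda^2\epsilon^2+O(\epsilon^3)$, and this expansion can be differentiated. Solving the system gives
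\[
Y=\frac{\beta+2\alpha\beta\epsilon}{\alpha+\beta}+O(\epsilon^2),\qquad X=1-\alpha\beta\epsilon^2+O(\epsilon^3).
\]

(3) Recall that $\Psi_1(a)=\int_0^\infty te^{-ta}(1-e^{-t})^{-1}dt$. So on each $I_m$, the function $\cN_x$ is the two-sided Laplace transform of a function with at most two sign changes. By Descartes' rule for Laplace transforms it has at most two zeros, counted with multiplicity. Hence $\cN''\ne0$ at the double zero $v_0$. The equation $\mathcal L\Phi_x=0$ gives
\[
\Phi_x-P_m=\rho\,\cN_x(v)-\tfrac12\rho^2\cN_x''(v)+O(\rho^3).
\]
Apply the implicit function theorem to $(\partial_\rho\Phi_x,\rho^{-1}\partial_v\Phi_x)$ at $(0,v_0)$. At distance $\delta$ along the inward normal, the critical point has $\rho\sim\cN_x(v_0)/\cN''(v_0)$, where $\cN_x(v_0)$ is a nonzero multiple of $\delta$. Therefore $\hh-P_m\sim\cN_x(v_0)^2/2\cN''(v_0)$. \qed

\section{Concavity and the free energy in one plane}\label{sec:concave}

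We now work in a single coordinate plane, spanned by $e_0$ and $e_1$ say, with weights of law $\Gamma(\nu)$ and $\nu\ge1$. Cut each tile along its diagonal from $x+e_0$ to $x+e_1$. A \emph{region} $R$ is a finite union of the resulting triangles.

Put $\eta_x=\log\gamma_x-\Psi_0(\nu)$. Let $Z_R(g)$ be the partition function with boundary values $g$ and centered energy $\sum\eta_x(h(x+e_1)-h(x+e_0))$, summed over the triangles $\{x,x+e_0,x+e_1\}$ of $R$. Put $\varphi_R(g)=\E\log Z_R(g)\ge0$. If $g$ is a real function whose increments along $e_0$, $e_1$ and $e_1-e_0$ lie in $[0,1]$, set
\[
\varphi_R(g)=\int_0^1\varphi_R(\lfloor g+t\rfloor)\,dt .
\]
This extension is Lipschitz in $g$ and is unchanged when a constant is added to $g$.

\begin{lemma}\label{lem:concave}
The function $\varphi_R$ is concave. For $0\le p_0\le p_1\le1$ and $r\times r$ squares $R$, the limit
\[
s_\nu(p)=\lim_{r\to\infty}r^{-2}\varphi_R(p)=\sup_rr^{-2}\varphi_R(p)
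\]
exists and is concave. Dilations of a parallelogram give the same limit per unit area.
\end{lemma}

\begin{proof}
The first claim is the standard fact that \eqref{eq:super} implies concavity of this extension \cite{Mur}. We recall the argument. Given height functions $g_1,\dots,g_l$, replace pairs $(g,g')$ by $(g\wedge(g'+c),(g-c)\vee g')$ with $c\in\{0,1\}$. This preserves $\sum g_i$ and does not decrease $\sum\varphi_R(g_i)$. The moves with $c=1$ reduce the sum of squares until all differences are at most $1$. The moves with $c=0$ then give $g_1\le\dots\le g_l\le g_1+1$. For such a chain, $\frac1l\sum\varphi_R(g_i)=\varphi_R(\frac1l\sum g_i)$.

The quantity $\varphi_R(p)$ is translation invariant, nonnegative, superadditive in $R$, and $O(|R|)$. The remaining claims follow by packing one shape with translates of another.
\end{proof}

The next lemma applies to a finite tiling or to a portion of a cylinder. The boundary values are either free or chosen independently of the weights, and the energy may contain an additional deterministic linear term. Let $\mathsf A(g)$ denote the mean logarithmic weight of a fixed configuration $g$; it is linear in $g$. With a large absolute constant $C$, put
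\[
\cE_\nu(r)=Cr\big(1+\sqrt{r/\nu}\big).
\]

\begin{lemma}\label{lem:coarse}
Suppose that disjoint $r\times r$ squares $R$ cover all but $A$ tiles. Let $Z$ be the partition function and $h$ a Gibbs sample. Then
\[
\E\log Z\le\E\,\mathsf A(h)+\sum_R\big(\E\varphi_R(h)+\cE_{\nu(R)}(r)\big)+O(A),
\]
where the implied constant depends only on the Gamma parameters.
\end{lemma}

\begin{proof}
Given the weights, $\log Z$ is the sum of three terms:
\begin{itemize}
\item the Gibbs mean of $\mathsf A(h)+\sum_R\log Z_R(h)$;
\item the Gibbs mean of the centered energy of the uncovered tiles;
\item the entropy of $h$ off the interiors of the squares.
\end{itemize}
The last two contribute at most $Cr$ per square, plus $O(A)$.

It remains to bound $\E\max_g(\log Z_R(g)-\varphi_R(g))$, where $g$ ranges over at most $2^{4r}$ boundary conditions. The function $\log Z_R(g)$ is $1$-Lipschitz in each $\eta_x$. Symmetrizing its martingale differences gives, for $0<t\le\nu/2$,
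\[
\E e^{t(\log Z_R(g)-\varphi_R(g))}\le\Big(\frac{\Gamma(\nu+t)\Gamma(\nu-t)}{\Gamma(\nu)^2}\Big)^{r^2}\le e^{Ct^2r^2/\nu}.
\]
So the expected maximum is at most $Cr/t+Ctr^2/\nu$. Take $t=\min(\sqrt{\nu/r},\nu/2)$.
\end{proof}

We will average Lemma \ref{lem:coarse} over the $r^2$ positions of a grid of squares. Let $W$ be a $B\times B$ window, and let $p_W$ be the average of $(h(x+e_0)-h(x),\,h(x+e_1)-h(x))$ over its tiles. Consider the restrictions of $h$ to all the $r\times r$ squares in $W$. By telescoping, their average is within $o(1)$ of a linear function of slope $p_W$, as $B\to\infty$. By concavity, uniformly in $h$,
\begin{equation}\label{eq:window}
\frac1{r^2}\sum_{R\subset W}\varphi_R(h)\le B^2\big(r^{-2}\varphi_R(p_W)+o(1)\big)\le B^2\big(s_\nu(p_W)+o(1)\big).
\end{equation}
Apply this to a single window with centered weights and boundary values $\lfloor p+t\rfloor$, with $t$ uniform in $[0,1]$. Letting $B\to\infty$ gives, for every $r\times r$ square $R$,
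\begin{equation}\label{eq:finite}
r^2s_\nu(p)-\cE_\nu(r)\le\varphi_R(p)\le r^2s_\nu(p).
\end{equation}

\begin{lemma}\label{lem:reflect}
We have $|s_\nu(p_0,p_1)-s_\nu(p_0,1-p_1+p_0)|\le C(p_0\nu^{-1/4}+\nu^{-3/2})$.
\end{lemma}

\begin{proof}
On each weighted triangle, the three indicators
\[
\mathsf b_x=h(x+e_0)-h(x),\qquad\mathsf g_x=h(x+e_1)-h(x+e_0),\qquad\mathsf a_x=1-h(x+e_1)+h(x)
\]
sum to $1$. The map $h\mapsto x_1-h(-x_0-x_1,x_1)$ exchanges $\mathsf a$ and $\mathsf g$, and sends squares to parallelograms. So $s_\nu(p_0,1-p_1+p_0)$ is the free energy at slope $p$ for the energy $\sum\eta_x\mathsf a_x$.

Replace each $\eta_x$ by $-\eta_x$ in turn. The first two moments agree and the third derivatives of $\log Z$ are bounded. So the cost per site is $O(\E|\eta_x|^3)=O(\nu^{-3/2})$. The energy is now $\sum\eta_x\mathsf g_x+\sum\eta_x\mathsf b_x-\sum\eta_x$. The last sum has mean zero, and
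\[
\Big|\sum\eta_x\mathsf b_x\Big|\le\nu^{-1/4}\sum\mathsf b_x+\nu^{5/4}\sum\eta_x^6 .
\]
The density of $\mathsf b$ is $p_0$, and $\E\eta_x^6=O(\nu^{-3})$.
\end{proof}

\section{Exact solution on a cylinder}\label{sec:cylinder}

Put $d=L+1$, and fix $2\le k\le d/2$ and $q>0$. Consider the cylinder $\Z^2/\langle(L,1)\rangle$, with weights of law $\Gamma(\nu)$, and height functions satisfying $h(x+(L,1))=h(x)+k$. Take $T$ rows of $L$ tiles with free boundary values, and include the extra factor $q^{-(h(0,T)-h(0,0))}$. We will compute
\[
\Lambda=\lim_{T\to\infty}T^{-1}\E\log Z .
\]

Number the $d$ edges of the path $(0,t)\to(L,t)\to(L,t+1)$ from its end. The edges along which $h$ increases form a $k$-subset of $\{1,\dots,d\}$, whose elements we call particles. One row acts on these subsets as follows. For $i=1,\dots,L$ in turn, a particle may jump from $i$ to an empty site $i+1$, with weight $\gamma_i$. Then all labels are shifted cyclically by $+1$, with a factor $q^{-1}$ if a particle goes from $d$ to $1$.

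\subsection{A stationary measure on the positive Grassmannian}
Let $V=(v_1,\dots,v_d)$ be a $k\times d$ matrix whose maximal minors $\Delta_I$ are positive. Extend it by $v_{i+d}=(-1)^{k-1}qv_i$. On the vector $(\Delta_I)$, the $i$th jump acts by $v_{i+1}\mapsto v_{i+1}+\gamma_iv_i$. The shift acts by replacing each $v_i$ with $v_{i-1}$. Define
\[
D_i=\det(v_{i-k+1},\dots,v_i),\qquad\mathcal W=\sum_{i=1}^d\frac{\det(v_{i-k+1},\dots,v_{i-1},v_{i+1})}{D_i}.
\]
For $0\le r\le k$ and $0\le c\le d-k$, let $\Delta_{r,c}=\det(v_1,\dots,v_{k-r},v_{k-r+c+1},\dots,v_{k+c})$. For $r,c\ge1$, let $z_{r,c}=\Delta_{r,c}/\Delta_{r-1,c-1}$.

We use the following facts from Marsh and Rietsch \cite{MR}; see also \cite{RW}. The $z_{r,c}$ identify the positive Grassmannian with $\R_{>0}^{k(d-k)}$, and each $\Delta_I/D_k$ is a Laurent polynomial in them with nonnegative coefficients. The measure $\Omega=\prod dz_{r,c}/z_{r,c}$ is invariant under the shift. Finally,
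\begin{equation}\label{eq:W}
\mathcal W=z_{1,1}+\sum_{r\ge2,\,c\ge1}\frac{z_{r,c}}{z_{r-1,c}}+\sum_{r\ge1,\,c\ge2}\frac{z_{r,c}}{z_{r,c-1}}+\frac q{z_{k,d-k}} .
\end{equation}
In particular, $e^{-\mathcal W}$ decays doubly exponentially in the variables $\log z_{r,c}$. Since $D_{k+1}/D_k=z_{k,1}$, the function
\[
\mathcal Z(\nu)=\int(D_k/D_{k+1})^\nu e^{-\mathcal W}\,\Omega
\]
is entire, and it is log-convex on $\R$.

\begin{prop}\label{prop:lyap}
We have $\Lambda=\mathcal Z'(\nu)/\mathcal Z(\nu)$. Moreover,
\begin{equation}\label{eq:MB}
\mathcal Z(\nu)=\frac1{(2\pi\ii)^kk!}\int\prod_{i=1}^kq^{-u_i}\,\Gamma(u_i)^L\,\Gamma(u_i-\nu)\prod_{i\ne j}\frac1{\Gamma(u_i-u_j)}\,du,
\end{equation}
where each $u_i$ runs over a vertical line to the right of all poles.
\end{prop}

\begin{proof}
Let $\mu_i$ be the probability measure proportional to $(D_{k+i-1}/D_{k+i})^\nu e^{-\mathcal W}\Omega$. We claim that the $i$th jump sends $\mu_i$ to $\mu_{i+1}$. By cyclic symmetry it suffices to take $i=1$.

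The map $v_2\mapsto v_2+\gamma v_1$ changes only the coordinate $z_{k,1}$, and it adds $\gamma$ to $y=z_{k,1}/z_{k-1,1}$. By \eqref{eq:W}, we have $\mathcal W=y+\kappa/y+\text{const}$ as a function of $y$, with $\kappa=z_{k,2}/z_{k-1,1}$. The substitution $y\mapsto\kappa/((1+t)y)$ gives
\[
(1+t)^{-\nu}\int_0^\infty y^{-\nu}e^{-(1+t)y-\kappa/y}\frac{dy}y=\kappa^{-\nu}\int_0^\infty y^{\nu}e^{-(1+t)y-\kappa/y}\frac{dy}y .
\]
This is the identity of Letac and Seshadri \cite{LS}. It says that adding an independent $\Gamma(\nu)$ variable to $y$ multiplies the density by $\kappa^{-\nu}y^{2\nu}$. Since $z_{k,1}^{-\nu}\kappa^{-\nu}y^{2\nu}=(D_{k+1}/D_{k+2})^\nu$, the claim follows.

The shift sends $\mu_d$ to $\mu_1$, so $\mu_1$ is stationary for a full row. The jumps do not change $D_k$, and the shift turns it into the new $D_{k+1}$. So the expected increment of $\log D_{k+1}$ per row is $\int\log(D_k/D_{k+1})\,d\mu_1=\mathcal Z'/\mathcal Z$. Logarithms of ratios of minors are integrable, so this is also the growth rate $\Lambda$.

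For \eqref{eq:MB}, view $t=1/z$ as the output of the geometric RSK correspondence applied to a $k\times(d-k)$ matrix $w$. By \cite[Theorems 3.1 and 3.2]{OSZ} and \eqref{eq:W}, we have $\Omega=\prod dw/w$ and $\mathcal W=\sum1/w_{r,c}+q\,\mathsf Z(w)$. Here $\mathsf Z(w)=t_{k,d-k}$ is the point-to-point polymer partition function. Also $t_{k,1}=\prod_rw_{r,1}$.

The Laplace transform formula of \cite[Theorem 3.8]{COSZ}, also given in \cite[Section 3]{OSZ}, states that when all $\theta_r+\hat\theta_c>0$,
\begin{multline*}
\int\prod_{r,c}w_{r,c}^{-\theta_r-\hat\theta_c}e^{-\sum1/w_{r,c}-q\mathsf Z(w)}\prod\frac{dw}w\\
=\frac{q^{\sum\theta_r}}{(2\pi\ii)^kk!}\int\prod_iq^{-u_i}\prod_{i,r}\Gamma(u_i-\theta_r)\prod_{i,c}\Gamma(u_i+\hat\theta_c)\prod_{i\ne j}\frac1{\Gamma(u_i-u_j)}\,du,
\end{multline*}
with vertical contours to the right of all poles. Both sides are entire in the parameters. Take $\hat\theta_1=-\nu$ and all other parameters zero.
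\end{proof}

\begin{rmk}
The free energy of one path on a ring was computed by Brunet and Derrida \cite{BD}. Stationary measures for several paths on the line were found by Barraquand and Le Doussal \cite{BLD}. The invariance above is closely related to Frieden's geometric $R$-matrix \cite{Fri}.
\end{rmk}

\subsection{The Brownian limit}
Fix $\lambda\in\R$, $a>0$ and an integer $\ell$. For large integers $M$, take
\[
\nu=M+\lambda,\qquad L=M\ell,\qquad\log q=L\Psi_0(\nu)+\ell a .
\]
Write $u_i=\nu+a+\ii y_i$ in \eqref{eq:MB}. As $M\to\infty$, the factor $q^{-u_i}\Gamma(u_i)^L$, divided by its value at $y_i=0$, tends to $e^{-\ell y_i^2/2}$. The product formula for $\Gamma$ bounds its modulus by $\exp(-c\min(\ell y_i^2,L|y_i|))$.

So by dominated convergence, a constant multiple of $b\mapsto\mathcal Z(\nu+b)$ converges to $G(a-b)$, locally uniformly for $\Re b<a$. Here
\[
G(a)=\E\prod_{i=1}^k\Gamma(a+\ii y_i),
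\]
and $(y_i)$ has density proportional to $\prod_ie^{-\ell y_i^2/2}\prod_{i<j}(y_i-y_j)\sinh\pi(y_i-y_j)$. As a limit of log-convex functions, $G$ is nonnegative and log-convex on $(0,\infty)$. The next proof shows that it is not identically zero when $\ell$ is large, so it is then positive. Hence
\begin{equation}\label{eq:LambdaG}
\lim_{M\to\infty}\Lambda=-G'(a)/G(a).
\end{equation}

With $\gamma_E$ denoting Euler's constant, define for all real $a$
\[
\ff(\rho,a)=\gamma_E\rho+\sum_{l\ge0}\Big(\frac12-\Theta\big(\rho,a+l+\tfrac12\big)-\frac\rho{l+1}\Big).
\]

\begin{lemma}\label{lem:G}
If $\ell\to\infty$ and $k/\ell\to\rho>0$, then $-\ell^{-1}G'(a)/G(a)\to\ff(\rho,a)$ for every $a>0$.
\end{lemma}

\begin{proof}
By the Harish-Chandra--Itzykson--Zuber formula, the $y_i$ are the eigenvalues of
\[
\mathrm{diag}\Big(\frac{2\pi}\ell\Big(j-\frac{k+1}2\Big)\Big)_{1\le j\le k}+\mathsf X,
\]
where $\mathsf X$ is Hermitian with density proportional to $e^{-\ell\operatorname{Tr}\mathsf X^2/2}$. This is the equispaced source ensemble of \cite{CW}.

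By Pastur's theorem \cite{Pas}, $\ell^{-1}\sum\delta_{y_i}$ converges to a symmetric measure $\mu$ of mass $\rho$, with bounded moments along the way. Its transform $g(u)=\int(u+\ii y)^{-1}d\mu(y)$ satisfies, for $u>0$,
\[
g=\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}\frac{dt}{u+g+\ii t}=\frac1\pi\arctan\frac{\pi\rho}{u+g}.
\]
This means that $g(u)=\frac12-\Theta(\rho,u+\frac12)$. The partial fraction expansion of $\Psi_0$ then gives
\[
\ff(\rho,a)=-\int\Psi_0(a+\ii y)\,d\mu(y).
\]
Since $\log G$ is convex, it suffices to show that $\ell^{-1}\log G(a)\to\int\log\Gamma(a+\ii y)\,d\mu$.

Fix a large $a_0$, and put $c=\Psi_0(a_0)$. For $\Re a>0$, define
\[
f_a(y)=\log\Gamma(a+\ii y)-\ii cy,\qquad S_a=\sum_if_a(y_i),\qquad\Xi(a)=\E e^{S_a-\E S_a}.
\]
We have $|\Re f_a'|\le\pi/2+1/(2\Re a)$. So Gaussian concentration bounds all exponential moments of $\Re(S_a-\E S_a)$, uniformly in $\ell$. In particular, the analytic functions $\Xi$ are locally uniformly bounded.

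Also $|f_{a_0}'(y)|\le\Psi_1(a_0)|y|$. The Gaussian Poincar\'e inequality gives $\E|S_{a_0}-\E S_{a_0}|^2\le C\Psi_1(a_0)^2$. Hence $|\Xi(a_0)-1|\le\frac12$ if $a_0$ is large enough.

By Montel's theorem, every subsequence has a further subsequence along which $\Xi$ converges to a nonzero analytic function. Along it, $\ell^{-1}\log|\Xi(a)|\to0$ off a discrete set. Shifting all contours by $\ii c/\ell$ shows that $\E e^{S_a}=e^{-kc^2/2\ell}G(a+c/\ell)$. Therefore $\ell^{-1}\log G(a+c/\ell)$ has the required limit on a dense set. Convexity finishes the proof.
\end{proof}

\subsection{The surface tension}
By Lemma \ref{lem:omega}, we have $\partial_a\ff=-\omega$, $\mathcal L\ff=0$ and $\ff(\rho,-a)=\ff(\rho,a)+a$. For $0<\tau<1$, define
\[
\fs(\rho,\tau)=\min_{a\in\R}\big(\ff(\rho,a)+a\tau\big).
\]
This function is smooth, and $\fs(\rho,\tau)=\fs(\rho,1-\tau)$. At $\tau=\omega(\rho,a)$ it satisfies
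\begin{equation}\label{eq:hess}
\partial_\tau\fs=a,\qquad\partial_\tau^2\fs=-1/K<0,\qquad\det\operatorname{Hess}\fs=-\ff_{\rho\rho}/\ff_{aa}=\pi^2+1/\rho .
\end{equation}
In particular $\fs$ is strictly concave. For constant weights the Hessian determinant is $\pi^2$. The extra term $1/\rho$ is the effect of disorder, and it has the form predicted by the replica calculations of \cite{Kar,EK}.

\begin{thm}\label{thm:tension}
For each $\lambda\in\R$, as $M\to\infty$, the concave functions
\[
S^M_\lambda(\rho,\tau)=M\,s_{M+\lambda}(\rho/M,\tau)-\rho\,\Psi_0(M+\lambda)
\]
converge to $\fs$ locally uniformly on $(0,\infty)\times(0,1)$.
\end{thm}

\begin{proof}
On the cylinder, the average slope $p$ of any configuration satisfies $Lp_0+p_1=k+o(1)$ as $T\to\infty$. The value of $\mathsf A$ per row is
\[
L\Psi_0(\nu)(p_1-p_0)-p_1\log q+o(1)=-Lp_0\Psi_0(\nu)-\ell ap_1+o(1).
\]
Cut the cylinder into a column of $L\times L$ squares. For a lower bound on $\Lambda$, impose $h=\lfloor p+t\rfloor$ on their boundaries and use \eqref{eq:finite}. For an upper bound, average Lemma \ref{lem:coarse} over the positions of the column, and argue as in \eqref{eq:window} with the whole cylinder as the window. For large $M$, this gives
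\[
\Big|\frac\Lambda\ell-\max_\tau\Big\{S^M_\lambda\Big(\frac{k-\tau}\ell,\tau\Big)-a\tau\Big\}\Big|\le\frac{\cE_\nu(L)}{L\ell}\le\frac C{\sqrt\ell},
\]
with $C$ independent of $M$.

Let $\ell=\ell(M)\to\infty$ slowly enough, and put $k=\lfloor\rho\ell\rfloor$. By \eqref{eq:LambdaG} and Lemma \ref{lem:G}, the maximum above tends to $\ff(\rho,a)$ for all rational $\rho,a>0$. The limit is differentiable and strictly convex in $a$, and $\omega(\rho,0)=\frac12$. By Legendre duality,
\[
S^M_\lambda\big((k-\tau)/\ell,\tau\big)\to\fs(\rho,\tau)\qquad\text{for }0<\tau<\tfrac12 .
\]
Lemma \ref{lem:reflect} gives $S^M_\lambda(\rho,\tau)-S^M_\lambda(\rho,1-\tau+\rho/M)\to0$, locally uniformly. So for a dense set of points $w\in(0,\infty)\times(0,1)$, there are $w_M\to w$ with $S^M_\lambda(w_M)\to\fs(w)$. For concave functions this implies locally uniform convergence.
\end{proof}

\section{Invariant planes and the limit shape}\label{sec:planes}

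\begin{prop}\label{prop:planes}
Let $p\in\overline\Sigma$ and $\delta>0$, and let $N$ be large enough. Put Gamma weights on the top tiling of an $N\times N\times N$ box with apex $y$. Let $h$ be Gibbs on it, with random boundary values that may depend on the weights. Then with probability at least $1-\delta$,
\[
\min_{\partial}(h-p)-\delta N\le h(y)-p\cdot y\le\max_\partial(h-p)+\delta N,
\]
where $\partial$ denotes the boundary of the tiling.
\end{prop}

\begin{proof}
By approximation we may assume that $p=\mathbf p(\rho,v)$. It suffices to construct one example in which, with high probability, $h-p$ is within a small multiple of $N$ of a constant on $\partial\cup\{y\}$. Indeed, by monotonicity the same then holds at $y$ for the boundary values $\lfloor p\rfloor$. Any other boundary values lie between two integer shifts of these.

\emph{Step 1: the fourth direction.} Fix a small $\epsilon>0$. Put $w_i=(\rho,p_i)$, $\nu_i=M+\lambda_i$ and $S_i=S^M_{\lambda_i}$. By Theorem \ref{thm:tension} and strict concavity, there is $\kappa>0$ such that for all large $M$,
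\begin{equation}\label{eq:penalty}
S_i(w)-S_i(w_i)\le\nabla\fs(w_i)\cdot(w-w_i)+\kappa(2\epsilon-|w-w_i|)
\end{equation}
on the whole domain of $S_i$. Uniform convergence gives this on the disc of radius $\epsilon$ around $w_i$, with the stronger penalty $-\kappa\epsilon$ on its boundary circle. Concavity then extends it outward.

By \eqref{eq:hess}, $\partial_\tau\fs(w_i)=v-\lambda_i$. Also $M\Psi_0(M+\lambda)=M\log M-\frac12+\lambda+o(1)$. So we can fix $M$ large enough that the three numbers
\[
c_i=v-\lambda_i+M\Psi_0(\nu_i)
\]
differ by at most $\kappa\epsilon$, and that $p_0:=\rho/M<p_1$. Set $\lambda_0=-M$, and extend $p$ to $\R^4$ using $p_0$.

\emph{Step 2: a larger model.} We write lattice paths as words in the directions, and put $T=N^2$. Consider tilings between the paths $0^T1^N2^N3^N$ and $3^N2^N1^N0^T$, with Gamma weights. The boundary values are $\lfloor p+t\rfloor$, with $t$ uniform in $[0,1]$.

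For $0\le s\le T$, let $\mathcal T_s$ be the tiling with three parts:
\begin{itemize}
\item the top tiling of the box $[0,N]^3$, placed at $x_0=s$;
\item the strip in direction $e_0$ over the path $1^N2^N3^N$, for $x_0\ge s$;
\item the strip in direction $e_0$ over the path $3^N2^N1^N$, for $x_0\le s$.
\end{itemize}
Let $\pi$ be one of the paths $1^N2^N3^N$, $1^N3^N2^N$ and $3^N2^N1^N$. Together they contain the boundary and the apex of the top tiling.

One flip moves a tile of the box by one step along $e_0$. Move the tiles that precede $\pi$ to $x_0=T$, and those that follow $\pi$ to $x_0=0$. The result is a tiling $\mathcal S_\pi$, independent of $s$, which consists of the full strip over $\pi$ and $O(N^2)$ other tiles. No vertex of $\pi+se_0$ is removed in the process. By Lemma \ref{lem:flip}, the heights on $\pi+se_0$ have the same joint law in $\mathcal T_s$ and in $\mathcal S_\pi$.

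It therefore suffices to show that in each $\mathcal S_\pi$, for large $N$,
\begin{equation}\label{eq:strip}
\frac1T\sum_{s=0}^{T-1}\E\max_{\pi+se_0}|h-p|\le9\epsilon N .
\end{equation}
For some $s$, the tiling $\mathcal T_s$ then gives the required example, by Markov's inequality.

\emph{Step 3: the strip.} The strip consists of three $T\times N$ rectangles, in the planes $(0,i)$. Imposing $h=\lfloor p+t\rfloor$ outside their interiors gives
\[
\E\log Z\ge\mathsf A(p)+TN\sum_is_{\nu_i}(p_0,p_i)-o(TN).
\]
For an upper bound, divide the rectangles into windows $W$ of side $B=\lfloor\sqrt N\rfloor$, leaving out $o(TN)$ tiles. Apply Lemma \ref{lem:coarse} and \eqref{eq:window}, letting $r\to\infty$ after $N\to\infty$. For a window in the plane $(0,i)$, put $w_W=(Mp_{W,0},p_{W,i})$. Comparing the two bounds and multiplying by $M$ gives
\[
\sum_WB^2\,\E\big[S_i(w_W)-S_i(w_i)+M\Psi_0(\nu_i)(p_{W,i}-p_i)\big]\ge-o(TN).
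\]

Now insert \eqref{eq:penalty}. On the strip $|h-p|=O(N)$, and on its two long sides $|h-p|\le1$. So the sum of $B^2(p_{W,0}-p_0)$ over each rectangle telescopes to $o(TN)$. The same holds for the sum of $B^2(p_{W,i}-p_i)$ over the whole strip. The terms in this second sum appear with the coefficients $c_i$, so they contribute at most $2\kappa\epsilon TN+o(TN)$. We conclude that
\[
\sum_WB^2\,\E|p_{W,i}-p_i|\le8\epsilon TN+o(TN).
\]
Finally, $\max_{\pi+se_0}|h-p|$ is at most $O(B)$ plus the sum of $B|p_{W,i}-p_i|$ over the row of windows containing $s$. This proves \eqref{eq:strip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Let $h$ be the growth process. For $x\in\overline\cC$, put
\[
g(x)=\inf\big\{c:\ \P(h(\lfloor nx\rfloor)>cn)\to0\text{ as }n\to\infty\big\}.
\]
The function $g$ is Lipschitz, and $g=\hh$ on $\partial\cC$ by \eqref{eq:bounds}. Suppose that $g>\hh$ somewhere on $\overline\cC\cap\{x_1+x_3\le1\}$. Then for some $\epsilon>0$, the function
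\[
g-\hh-\epsilon(x_1-x_2+x_3)
\]
has a positive maximum on this compact set. It is attained at a point $y\in\cC$. By Proposition \ref{prop:candidate}, $p=\nabla\hh(y)$ exists and lies in $\overline\Sigma$.

Take the box with apex $y$ and a small side $\delta$. It lies in the same compact set. On the boundary of its top tiling, $x_1-x_2+x_3$ is smaller than at $y$ by at least $\delta$. So for small $\delta$, on this boundary,
\[
g(x)\le g(y)+p\cdot(x-y)-\epsilon\delta/2 .
\]
Dilate the box by $n$. Since $h$ is Lipschitz, the corresponding bound for $h/n$, with $\epsilon\delta/3$ in place of $\epsilon\delta/2$, holds on the whole boundary with probability tending to $1$. Proposition \ref{prop:planes} then gives $g(y)\le g(y)-\epsilon\delta/4$, a contradiction.

Hence $g\le\hh$. The lower bound follows by the same argument with the inequalities reversed. So $h(\lfloor nx\rfloor)/n\to\hh(x)$ in probability for each $x$. Lemma \ref{lem:aztec} and the Lipschitz property give the theorem.
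\end{proof}

\section{Freezing outside the arctic curve}\label{sec:frozen}

It remains to prove Theorem \ref{thm:arctic}(3). Reflection in the horizontal axis exchanges $\alpha$ with $\beta$, $\cF_0$ with $\cF_3$, and $\cF_1$ with $\cF_2$. So we may assume that $m\in\{0,1\}$.

Put $\sigma=(-1)^m$, and let $\epsilon_i=\sgn(v-\lambda_i)$ for $v\in I_m$. Let $y=(j,-i,n-j)$ be the point in question, and let $Q$ be the box with opposite corners $0$ and $y$. Let $x_*$ and $x^*$ be the corners of $Q$ at which $\sigma\epsilon\cdot x$ is smallest and largest. They divide the common boundary of its two tilings into two halves.

\subsection{A single path as a barrier}
On either tiling, consider the functions $\chi$ with values in $\{0,1\}$ such that $\chi(x_*)=0$, $\chi(x^*)=1$, and $P_m+\sigma\chi$ is a height function. Such a function is nondecreasing along each $\sigma\epsilon_ie_i$. The edges on which it changes form a directed path, from one half of the boundary (the entrance) to the other (the exit).

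To describe its steps, label the edges of a tile $(x;i,j)$ by
\[
\mathsf a=[x,x+e_i],\quad\mathsf b=[x+e_i,x+e_i+e_j],\quad\mathsf c=[x,x+e_j],\quad\mathsf d=[x+e_j,x+e_i+e_j].
\]
We measure weights relative to the weight of $P_m$.
\begin{itemize}
\item If $\epsilon_j=1$, the steps are $\mathsf a\to\mathsf c$ and $\mathsf b\to\mathsf d$ with weight $1$, and $\mathsf b\to\mathsf c$ with weight $\gamma$. This is the strict-weak polymer.
\item If $\epsilon_j=-1$, the steps go from $\mathsf a$ or $\mathsf c$ to $\mathsf b$ or $\mathsf d$, each with weight $1/\gamma$. This is the log-Gamma polymer.
\end{itemize}

Fix $v,v'\in I_m$ with $\sigma(v-v')>0$. Choose positive functions $F$ on the exit and $F^*$ on the entrance, with $F(x_*)=F^*(x_*)=1$. Their ratios are independent of each other and of the weights, with
\begin{equation}\label{eq:burke}
\frac{F(x+e_i)}{F(x)}\sim\Gamma(|v-\lambda_i|),\qquad\frac{F^*(x)}{F^*(x+e_i)}\sim\Gamma(|v'-\lambda_i|).
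\end{equation}
Extend them to each tiling by the relations
\[
F(x+e_i)=\gamma F(x)+\epsilon_jF(x+e_j),\qquad F^*(x+e_j)=\gamma F^*(x+e_i+e_j)+\epsilon_jF^*(x+e_i).
\]
These are the backward and forward recursions for the polymer partition function.

For either function, a tile turns two ratios $r,r'$ into $\big(r'+\gamma,\,\frac{rr'}{r'+\gamma}\big)$ or into $\big(\frac{\gamma r}{r+r'},\,\frac{\gamma r'}{r+r'}\big)$. By Lukacs' property, its ratios remain independent, with the laws \eqref{eq:burke}, along each monotone path from $x_*$ to $x^*$ made of edges of $Q$. This is the Burke property of \cite{Sep,CSS}.

Multiply the weight of a directed path by the value of $F^*$ at the upper end of its first edge, and by the value of $F$ at the lower end of its last edge. The total weight of the paths through $[x,x+e_i]$ is then $F(x)F^*(x+e_i)$. Let $\mathsf M(x)$ be the total weight of $\{\chi(x)=1\}$. It is the sum of these products along a monotone path from $x_*$ to $x$.

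\begin{lemma}\label{lem:barrier}
Given the weights, the probability that $h(y)\ne P_m(y)$ is at most $\mathsf M(y)/\mathsf M(0)$. Here $\mathsf M(y)$ is computed on the top tiling and $\mathsf M(0)$ on the bottom tiling.
\end{lemma}

\begin{proof}
Sample $\chi$ on the bottom tiling, proportionally to its weight. Evolve $P_m+\sigma\chi$ using the same coins as $h$; these are independent of the sample. By Lemma \ref{lem:flip}, the result on the top tiling is again a weighted sample, with the same total mass.

By \eqref{eq:bounds}, the function $f=\sigma(h-P_m)$ is nonnegative. In terms of $f$, the two options in \eqref{eq:rule} take the forms $\max(f',f'')$ and $\min(f',f''+1)$, where $f',f''$ are values at neighboring vertices. Both are monotone and commute with truncation at $1$. So $\min(f,1)$ and $\chi$ evolve by the same monotone rule.

If $\chi(0)=1$, then $\min(f,1)\le\chi$ on the bottom tiling. For $m=0$, this is because each point with $f>0$ is reached from $0$ by steps $e_1$, $e_3$ and $e_3-e_2$, along which $\chi$ is nondecreasing. For $m=1$, the same holds with the steps $-e_2$ and $e_3$.

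So $\chi(0)=1$ and $f(y)>0$ together imply $\chi(y)=1$. The first two events are independent given the weights, and the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arctic}(3)}
Let $x=y/n\in\mathcal K\cap\cF_m$, and put $\mu=-\min_{I_m}\sigma\cN_x\ge0$. All zeros of $\cN_x$ in $I_m$ lie in a compact set depending only on $\mathcal K$. Moving $x$ a distance $C\mu$ toward a fixed point of $\cD$ makes $\sigma\cN_x$ positive on $I_m$. So $\mu\ge cbn^{-1/3}$.

The second derivative of $\cN_x$ is bounded on that compact set. So $\sigma\cN_x\le-\mu/2$ on an interval of length $c\sqrt\mu$. Let $v,v'$ be its endpoints, ordered as above, and put
\[
U(z)=\sum_iz_i\big(\Psi_0(|v-\lambda_i|)-\Psi_0(|v'-\lambda_i|)\big)=\int_{v'}^v\cN_z(w)\,dw .
\]
Then $U(y)\le-t$, where $t=cn\mu^{3/2}$, and $U$ is increasing along each $\sigma\epsilon_ie_i$.

Consider the paths along the edges of $Q$ from $x_*$ to $0$ and from $x_*$ to $y$. For an edge $[z,z+e_i]$ on either path, $\log F(z)$ and $\log F^*(z+e_i)$ are each a sum of $O(n)$ independent terms with uniform exponential moments. Their sum has mean $U(z)-U(x_*)+O(1)$.

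By Bernstein's inequality, all these sums are within $t/3$ of their means, except with probability $Cne^{-ct^2/n}$. On this event, bound $\mathsf M(0)$ below by its last term, and use the monotonicity of $U$ to bound $\mathsf M(y)$ above. This gives
\[
\mathsf M(y)/\mathsf M(0)\le Cn\,e^{U(y)+2t/3}\le Cn\,e^{-t/3}.
\]
Since $t\le Cn$ and $t^2/n\ge cb^3$, Lemmas \ref{lem:barrier} and \ref{lem:aztec} complete the proof. \qed

\end{document}
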